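\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{cor}[theorem]{{\sc Corollary}}
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{prop}[theorem]{{\sc Proposition}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\sc Remark}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Bnorm}[1]{\Bigl\lVert #1\Bigr\rVert}
\newcommand{\op}[1]{\lvert #1\rvert_{\mathrm{op}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Id}{Id}

\begin{document}
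\title[Gaussian coupling on product spaces]{A dimension-free Gaussian coupling on product spaces with applications to KMT theorems for degenerate $U$-statistics, multivariate empirical processes and VC classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a Hilbert space valued functional of $n$ independent random variables whose Hoeffding decomposition has bounded degree. We couple $F$ with the Gaussian chaos that has the same coefficients, in such a way that the error in every fixed direction is at most the effect of resampling one variable, times a power of $\log n$. The bound depends neither on the dimension nor on the underlying spaces, and it requires no non-degeneracy. It yields approximations of Koml\'os--Major--Tusn\'ady (KMT) type in three settings: a) the martingale generated by any functional of bounded degree, including degenerate $U$-statistics of any order with an arbitrary bounded kernel, b) the empirical distribution function of an arbitrary law on $\R^d$, with rate $n^{-1/2}(\log n)^{d+O(1)}$ for every $d$, and c) empirical processes indexed by classes of VC type. All three rates are optimal up to logarithmic factors. The main tool is a family of polynomial spectral cutoffs adapted to the Jacobian of a Gaussian polynomial.
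\end{abstract}

\maketitle

\section{Introduction}\label{intro}
\subsection{Overview}
In \cite{Doe24}, D\"obler develops the Malliavin calculus on product spaces around the idea that the Hoeffding decomposition should be treated like a Wiener--It\^o expansion. He obtains normal approximation bounds for a single real functional, among them a de Jong theorem in which the price for non-Gaussian inputs is the square root $\rho(F)$ of the maximal influence. Comparable bounds for random vectors are left there to later work.

The analogy between the two expansions is made precise by the \textit{invariance principle} \cite{Rot79,MOO10,NPR10,HAO24}: a functional of bounded degree with small influences has nearly the same law as the Gaussian chaos with the same coefficients, whether or not that law is close to normal. For sums, much more is known. Koml\'os, Major and Tusn\'ady \cite{KMT75} couple an entire random walk, or an entire empirical distribution function on $\R$, with its Gaussian counterpart, and their error exceeds the size of one summand only by a logarithm. Their construction is a dyadic scheme of conditional quantile transforms and relies on additivity. Even for sums, its extensions lose a power of $n$ once the index set consists of the orthants of $\R^3$.

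The aim of this paper is a coupling of KMT strength for all functionals of bounded degree, with values in spaces of any dimension. Let $X_1,\dotsc,X_n$ be independent, and let $F$ be a functional of them with values in a separable Hilbert space. Suppose that $F$ has \textit{degree at most $p$}, which means that its Hoeffding components $F_M$ vanish for $|M|>p$. Denote by $F^\gamma$ its Gaussian counterpart (see Subsection \ref{setup}), and put
\[
D_kF:=F-\E[F\,|\,X_j,\ j\neq k],\qquad \rho_r(F):=\max_{k\le n}\,\bigl(\E|D_kF|^r\bigr)^{1/r},
\]
so that $\rho_2(F)=\rho(F)$. Our main result, Theorem \ref{main}, provides for each $q\ge\max(2,\log n)$ a single coupling under which
\begin{equation}\label{mainintro}
\sup_{|\theta|\le1}\ \bigl\lVert\ip{\theta}{F-F^\gamma}\bigr\rVert_q\le q^A\rho_{q^A}(F),
\end{equation}
where $A$ depends only on $p$. From \eqref{mainintro} we deduce
\begin{enumerate}[1)]
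\item a KMT theorem for the martingale $(\E[F|X_1,\dotsc,X_k])_{k\le n}$ of any real functional of bounded degree, and in particular for degenerate $U$-statistics of any order.
\item a KMT theorem with polylogarithmic error for the empirical distribution function, in every dimension and for every distribution.
\item a strong approximation with the optimal power of $n$ for classes of VC type on arbitrary probability spaces.
\end{enumerate}

Several ideas in the proofs are borrowed. Producing a coupling by integrating a velocity field along an interpolation goes back to Otto and Villani \cite{OV00} and was used for sums by Bonis \cite{Bon20}. Kane \cite{Kan17} studies Gaussian polynomials through their restrictions to spheres spanned by independent copies of the input. Our splitting of a cubic term imitates the paraproducts of harmonic analysis. Passing from a bound in each direction to a uniform bound, by factorizing through a Hilbert space, is a method of discrepancy theory \cite{Ban98,MNT20}. The new ingredients are the spectral cutoffs of Proposition \ref{cutoff} and the integration-by-parts formula of Proposition \ref{ibp}.

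In the three applications that follow, $n\ge2$ and $q\ge\max(2,\log n)$. The Gaussian objects are constructed on an enlargement of the probability space, and the coupling may depend on $n$ and $q$. An error with $L^q$-norm at most $B$ exceeds $eB$ with probability at most $e^{-q}$, so the main case is $q\asymp\log n$. We do not determine the optimal powers of the logarithm.

\subsection{A KMT theorem for functionals of bounded degree}
For a real functional $F$ let $\F_k:=\sigma(X_1,\dotsc,X_k)$ and $F_k:=\E[F|\F_k]$. The counterparts $F_k^\gamma$, $k\le n$, form a martingale in a finite sum of Wiener chaoses.

\begin{theorem}[Nonlinear KMT theorem]\label{kmt}
For every $p$ there is an $A=A(p)$ with the following property. If $F$ is real and has degree at most $p$, then there is a coupling with
\[
\Bnorm{\max_{k\le n}|F_k-F_k^\gamma|}_q\le q^A\rho_{q^A}(F).
\]
\end{theorem}

Suppose now that the $X_k$ have a common law $\mu$ on a space $E$. Let $h:E^p\to[-1,1]$ be symmetric and measurable with $\int h(x_1,\dotsc,x_p)\mu(dx_1)=0$, and put
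\[
U_k:=\sum_{1\le i_1<\dots<i_p\le k}h(X_{i_1},\dotsc,X_{i_p}),\qquad \mathcal I_t:=\frac1{p!}I_p\bigl(\1_{[0,t]^p}\otimes h\bigr).
\]
Here $I_p$ is the multiple Wiener--It\^o integral with respect to a Gaussian white noise on $\R_+\times E$ with intensity $dt\otimes\mu$.

\begin{cor}\label{ustat}
With $A=A(p)$, there is a coupling such that
\[
\Bnorm{\max_{k\le n}n^{-p/2}|U_k-\mathcal I_k|}_q\le\frac{q^A}{\sqrt n}.
\]
\end{cor}

\begin{remark}
\begin{enumerate}[(a)]
\item For Rademacher variables, hypercontractivity gives $\rho_r(F)\le r^{p/2}\rho(F)$. The whole path is then approximated within $\rho(F)$ times a power of $\log n$. No hypercontractivity is assumed in Theorem \ref{kmt}, though. For instance, let $F$ count the monochromatic edges in a uniform $c$-coloring of a graph of maximal degree $\Delta$. Then $D_kF$ is a centered binomial variable, so $\rho_r(F)\le Cr\sqrt{1+\Delta/c}$ with an absolute constant $C$.
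\item The functional de Jong theorem of \cite{DKP22} treats the case in which the martingale has a Gaussian limit. Theorem \ref{kmt} needs no assumption on the limit.
\item Strong approximation of $U$-statistics by multiple integrals goes back to Dehling, Denker and Philipp \cite{DDP84}. The polynomial rates known to us require regularity of the kernel or information on its spectrum. In Corollary \ref{ustat} the kernel is only bounded and may depend on $n$. For Hoeffding rank two, a fixed kernel and the single time $k=n$, sharp Kolmogorov rates are given in \cite{LLSSX26}.
\item The factor $n^{-1/2}$ is optimal. For Rademacher variables and $h=x_1\cdots x_p$, the statistic $U_n$ is a function of $\sum_kX_k$. With probability at least $3/4$ it therefore lies in a fixed set of $O(\sqrt n)$ points. The law of $n^{-p/2}\mathcal I_n$ is absolutely continuous and does not depend on $n$. Hence, under every coupling, the error is at least $c_pn^{-1/2}$ with probability at least $1/2$.
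\end{enumerate}
\end{remark}

\subsection{A KMT theorem for the multivariate empirical process}
Let the $X_k$ be i.i.d.\ in $\R^d$ with an arbitrary distribution function $H$, and let
\[
S(k,x):=\sum_{i\le k}\bigl(\1_{\{X_i\le x\}}-H(x)\bigr),\qquad x\in\R^d,
\]
where the inequality is read coordinatewise. A \textit{Kiefer process} for $H$ is a centered Gaussian process $K$ with covariance $\E[K(k,x)K(l,y)]=(k\wedge l)(H(x\wedge y)-H(x)H(y))$.

\begin{theorem}[Multivariate KMT theorem]\label{emp}
There are an absolute constant $A$ and constants $C_d$ such that, for every $d$ and $H$, one can construct a Kiefer process with
\[
\Bnorm{\max_{k\le n}\,\sup_{x\in\R^d}|S(k,x)-K(k,x)|}_q\le C_d\,q^A(\log n)^d.
\]
In particular, the empirical process $n^{-1/2}S(n,\cdot)$ can be coupled with an $H$-Brownian bridge so that their expected uniform distance is $O\bigl(n^{-1/2}(\log n)^{d+A}\bigr)$.
\end{theorem}

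\begin{remark}
\begin{enumerate}[(a)]
\item For $d=1$, \cite{KMT75} gives the sharper errors $\log n$ at time $n$ and $\log^2n$ for the whole process. Tusn\'ady \cite{Tus77} obtained $\log^2n$ at time $n$ for the uniform law on the square. Whether a polylogarithmic error is possible for $d\ge3$ is a question that dates from these papers. All earlier bounds for $d\geq3$ that we know of grow like a positive power of $n$, even for the uniform law; see \cite{Bor82,CH88,Mas89,Rio94,CY25}.
\item For the uniform law on the cube, Beck \cite{Bec85} proved a lower bound of order $(\log n)^{(d-1)/2}$. The exponent of the logarithm must therefore grow linearly in $d$, as it does in Theorem \ref{emp}.
\end{enumerate}
\end{remark}

\subsection{Strong approximation for classes of VC type}
Let the $X_k$ be i.i.d.\ with law $\mu$ on an arbitrary space $E$, and put $\alpha_n(g):=n^{-1/2}\sum_{k\le n}(g(X_k)-\int g\,d\mu)$. Let $\Cl$ be a countable class of measurable functions $E\to[-1,1]$. We say that $\Cl$ is of \textit{VC type $(C_0,\beta)$} if, for every probability measure $\lambda$ on $E$ and every $\eps\in(0,1]$, it contains an $\eps$-net for the $L^2(\lambda)$-distance with at most $(C_0/\eps)^\beta$ elements.

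\begin{theorem}\label{vc}
Let $\Cl$ be of VC type $(C_0,\beta)$ with $\beta\ge2$. Then one can construct a centered Gaussian process $\mathbb B$ with the covariance of $\alpha_n$ such that
\[
\Bnorm{\sup_{g\in\Cl}|\alpha_n(g)-\mathbb B(g)|}_q\le C\,q^An^{-1/\beta},
\]
where $A$ is absolute and $C$ depends only on $C_0$ and $\beta$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item In this generality, Berthet and Mason \cite{BM06} obtained the rate $n^{-1/(2+5\beta)}$ up to logarithms. The faster rates in \cite{Mas89,Kol94,Rio94,CY25} use additional structure, such as bounded variation or approximability by Haar functions. For sets of VC dimension $V$ one may take $\beta=2V$ by \cite{Hau95}. This gives $n^{-1/(2V)}$, which corresponds to Matou\v sek's discrepancy bound \cite{Mat95}.
\item The exponent $1/\beta$ is optimal. Let $n$ be a power of $2$, let $\mu$ be uniform on $n$ points, and let $\Cl$ consist of the $n$ Walsh functions multiplied by $n^{-1/\beta}$. This class is of type $(2,\beta)$. By Parseval's identity, the squared error is at least $n^{-2/\beta}\sum_x(\alpha_n-\mathbb B)(\1_{\{x\}})^2$. Each of the $n$ summands has expectation at least $c/n$, because $\sqrt n\,\alpha_n(\1_{\{x\}})$ is an integer.
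\end{enumerate}
\end{remark}

Section \ref{poly} contains the Gaussian analysis, and Section \ref{coupling} uses it to prove \eqref{mainintro}. The three applications are derived in Section \ref{proofs}.

\section{Integration by parts for Gaussian polynomials}\label{poly}
\subsection{Setup and notation}\label{setup}
We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, $\op{\cdot}$ for the operator norm, and $\norm{Y}_w:=(\E|Y|^w)^{1/w}$.

Let $X_k$ have law $\mu_k$, and let $F$ be a square-integrable functional of $X_1,\dotsc,X_n$ of degree at most $p$, with values in a separable Hilbert space $\Hs$. We may assume that the underlying $\sigma$-fields are countably generated. Choose an orthonormal basis $(e_{k,a})_a$ of the centered functions in $L^2(\mu_k)$ and independent standard Gaussian variables $G_{k,a}$. Expanding the Hoeffding components gives coefficients $c_{M,a}\in\Hs$, and these define the \textit{Gaussian counterpart} of $F$:
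\[
F=\sum_{|M|\le p}\sum_{a}c_{M,a}\prod_{k\in M}e_{k,a_k}(X_k),\qquad F^\gamma:=\sum_{|M|\le p}\sum_{a}c_{M,a}\prod_{k\in M}G_{k,a_k}.
\]
The map $F\mapsto F^\gamma$ is a linear $L^2$-isometry. By rotation invariance, the law of $F^\gamma$ does not depend on the bases. For $p=1$, it is the Gaussian law with the mean and covariance of $F$. Any joint law for $(F,F^\gamma)$ with the right marginals can be realized on an enlargement of the probability space, by sampling first $F^\gamma$ and then $(G_{k,a})$ from regular conditional distributions.

In the rest of this section, $G$ is a standard Gaussian vector in $\R^N$, all target spaces are finite-dimensional Euclidean spaces, and functions on $\R^N$ are identified with their values at $G$. The divergence of a vector field $R$ is $\delta(R)(x):=\ip{x}{R(x)}-\operatorname{div}R(x)$. With $\partial_R\varphi:=\ip{R}{\nabla\varphi}$ one has $\E[\partial_R\varphi]=\E[\varphi\,\delta(R)]$. A vector-valued polynomial $R$ of degree at most $l$ satisfies the hypercontractive bound (see \cite[Chapter 5]{Jan97})
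\begin{equation}\label{hyper}
\norm{R}_w\le w^{l/2}\norm{R}_2,\qquad w\ge2.
\end{equation}

\subsection{Two lemmas on polynomials}
We will differentiate polynomials whose degree is a power of $q$, and for them \eqref{hyper} is too weak. The following Bernstein--Markov inequalities take its place. Sharper results of this type can be found in \cite{EI20,CCLZ26}.

\begin{lemma}\label{bern}
Let $R$ be a vector-valued polynomial of degree at most $l$ and let $w\ge2$. Then $\norm{\nabla R}_w\le l\norm{R}_w$. If $R$ has values in $\R^N$, then also $\norm{\delta(R)}_w\le(l+1)\sqrt w\,\norm{R}_w$.
\end{lemma}

\begin{proof}
Schur's inequality \cite[Section 5.1]{BE95} states that a real polynomial $\varphi$ of degree less than $k$ satisfies
\[
\max_{|t|\le1}|\varphi(t)|\le k\max_{|t|\le1}\sqrt{1-t^2}\,|\varphi(t)|.
\]
By duality it also holds for coefficients in a normed space. Let $G'$ be an independent copy of $G$, put $G_t:=tG+\sqrt{1-t^2}\,G'$, and let $T_tR:=\E[R(G_t)|G]$. The operator $T_t$ multiplies the $j$-th chaos by $t^j$. Thus $T_t\nabla R$ and $\delta(T_tR)$ are polynomials in $t$ of degree less than $l$ and $l+1$, respectively.

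We have $\sqrt{1-t^2}\,T_t\nabla R=\E[R(G_t)\otimes G'|G]$. By the inequalities of Bessel and Jensen, its $L^w$-norm is at most $\norm{R}_w$. For smooth compactly supported $\psi$,
\[
\sqrt{1-t^2}\,\E[\psi\,\delta(T_tR)]=\sqrt{1-t^2}\,\E\ip{R(G)}{\nabla\psi(G_t)}=\E\bigl[\psi(G_t)\ip{R(G)}{G'}\bigr].
\]
Hence $\sqrt{1-t^2}\,\norm{\delta(T_tR)}_w\le\norm{\ip{R(G)}{G'}}_w\le\sqrt w\,\norm{R}_w$. Both claims follow from Schur's inequality at $t=1$.
\end{proof}

Let $G^1=G,G^2,\dotsc,G^m$ be independent copies of $G$. For $\omega$ in the unit sphere of $\R^m$ put $G^\omega:=\sum_i\omega_iG^i$, and write $d\omega$ for the uniform distribution on this sphere. A function of $(G^1,\dotsc,G^m)$ is called \textit{invariant} if it does not change when $(G^i)_i$ is replaced by $(\sum_jO_{ij}G^j)_i$ for an orthogonal $m\times m$ matrix $O$. The next lemma shows that conditioning on $G$ turns any invariant function, however rough, into one that is very close to a polynomial.

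\begin{lemma}\label{inv}
Let $w\ge2$, $l\ge1$ and $m\ge64w^2l$. Let $\Pi\in L^{2w}$ be a vector-valued invariant function, let $P:=\E[\Pi|G]$, and let $P^{<l}$ be the sum of the chaos components of $P$ of order less than $l$. Then
\[
\norm{P-P^{<l}}_w\le3\cdot2^{-l/w}\norm{\Pi}_{2w}.
\]
\end{lemma}

\begin{proof}
Denote the chaos components by $P_i$. Fix $1\le j\le l$ and put $h:=\sum_{i\ge j}P_i$. By invariance, $(\Pi,G^\omega)$ has the law of $(\Pi,G)$ for every $\omega$. Therefore
\[
\norm{h}_2^2=\E\ip{\Pi}{h(G)}=\E\Bigl\langle\Pi,\int h(G^\omega)\,d\omega\Bigr\rangle.
\]
The vectors $G^\omega$ and $G^{\omega'}$ have correlation $\ip{\omega}{\omega'}$, so
\[
\Bnorm{\int h(G^\omega)\,d\omega}_2^2=\sum_{i\ge j}\norm{P_i}_2^2\int\omega_1^i\,d\omega\le\norm{h}_2^2\int|\omega_1|^j\,d\omega\le\Bigl(\frac jm\Bigr)^{j/2}\norm{h}_2^2.
\]
It follows that $\norm{h}_2\le(j/m)^{j/4}\norm{\Pi}_2\le(8w)^{-j/2}\norm{\Pi}_2$.

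The case $j=l$ gives $\norm{P-P^{<l}}_2\le2^{-l}\norm{\Pi}_2$. For $0\le j<l$, \eqref{hyper} gives $\norm{P_j}_{2w}\le2^{-j}\norm{\Pi}_2$, and so $\norm{P-P^{<l}}_{2w}\le3\norm{\Pi}_{2w}$. Now use $\norm{\cdot}_w\le\norm{\cdot}_2^{a}\norm{\cdot}_{2w}^{1-a}$ with $a=1/(w-1)$.
\end{proof}

\subsection{Spectral cutoffs adapted to a polynomial}\label{cutoffs}
From here until the end of Subsection \ref{preps}, $q$ is an integer that exceeds a sufficiently large $q_0(p)$, and
\[
u:=q^3,\qquad v:=2q^3.
\]
We write $a\lesssim b$ if $a\le q^Cb$ for some $C$ that depends only on $p$. Let $\Hs$ be finite-dimensional, let $f:\R^N\to\Hs$ be a polynomial of degree at most $p$, and let $J(x):\R^N\to\Hs$ be its Jacobian. We assume only the crude bound
\begin{equation}\label{crude}
\norm{J}_2\le e^q.
\end{equation}

If $f$ is linear, the spectral projection of $J^*J$ for the interval $[0,4^j]$ has all four properties listed below. For nonlinear $f$ this projection depends on $x$ in an irregular way. The point of the proposition is that it can be replaced by a polynomial of moderate degree.

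\begin{prop}[Polynomial spectral cutoffs]\label{cutoff}
There are $N\times N$ matrix-valued polynomials $Q_0,\dotsc,Q_{2q}$ of degree at most $q^5$, with $Q_{2q}=\Id$, such that for all $j$ and all $\xi\in\R^N$:
\begin{enumerate}[{\normalfont (i)}]
\item $\norm{\,\op{Q_j}}_v\le2$,
\item $\norm{\,\op{JQ_j}}_v\lesssim2^j$,
\item $\norm{(\Id-Q_j)\xi}_v\lesssim2^{-j}\norm{J\xi}_2$,
\item $\norm{JQ_j\xi}_v\lesssim\norm{J\xi}_2$.
\end{enumerate}
\end{prop}

\begin{proof}
For $j=2q$ the claims follow from \eqref{hyper} and \eqref{crude}. Let $j<2q$, and put $l:=q^5$ and $m:=256v^2l$. Define
\[
\Sigma:=\int J(G^\omega)^*J(G^\omega)\,d\omega,
\]
and let $\Pi$ be the spectral projection of $\Sigma$ for the interval $(4^j,\infty)$. Both are invariant.

The restrictions to the sphere of the polynomials of degree at most $p$ on $\R^m$ form a rotation invariant space of dimension at most $\Lambda:=(m+1)^p\lesssim1$. On the diagonal, its reproducing kernel is constant and equal to this dimension. Hence $\max|R|^2\le\Lambda\int|R|^2d\omega$ for each $R$ in the space. Applied to the coordinates of $\omega\mapsto J(G^\omega)y$, this gives
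\[
|J(G)y|^2\le\Lambda\ip{\Sigma y}{y}\qquad\text{for all }y\in\R^N.
\]
By the spectral theorem we obtain, with $J=J(G)$,
\begin{equation}\label{spec}
\op{J(\Id-\Pi)}^2\le\Lambda4^j,\qquad|\Pi\xi|^2\le4^{-j}\ip{\Sigma\xi}{\xi},\qquad|J(\Id-\Pi)\xi|^2\le\Lambda\ip{\Sigma\xi}{\xi},
\end{equation}
as well as $|\Pi|^2\le\operatorname{tr}\Sigma$. Jensen's inequality, \eqref{hyper} and \eqref{crude} give
\begin{equation}\label{spec2}
\norm{\ip{\Sigma\xi}{\xi}^{1/2}}_{4v}\le\norm{J\xi}_{4v}\lesssim\norm{J\xi}_2,\qquad\norm{\Pi}_{4v}\le\norm{J}_{4v}\lesssim e^q.
\end{equation}

Let $P:=\E[\Pi|G]$. Then $\op{\Id-P}\le1$. Since $J$ is a function of $G$, conditioning in \eqref{spec} and using \eqref{spec2} shows that $\Id-P$ satisfies (ii)--(iv). We set
\[
Q_j:=\Id-P^{<l}=\Id-P+R,\qquad R:=P-P^{<l}.
\]
Lemma \ref{inv} with $w=2v$, applied to $\Pi$ and to $\Pi\xi$, yields
\[
\norm{R}_{2v}\lesssim2^{-q^2/4}e^q,\qquad\norm{R\xi}_{2v}\lesssim2^{-q^2/4}2^{-j}\norm{J\xi}_2.
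\]
By H\"older's inequality, $\norm{JR}_v$ and $\norm{JR\xi}_v$ obey the same bounds with a further factor $\norm{J}_{2v}\lesssim e^q$. As $q$ is large, (i)--(iv) follow.
\end{proof}

\subsection{An integration-by-parts formula}
We keep the notation of Subsection \ref{cutoffs}. Let $Z$ be a standard Gaussian vector in $\Hs$ independent of $G$, let $s\ge1$, and put
\[
U:=f(G)+sZ.
\]
Derivatives and divergences now refer to the Gaussian vector $(G,Z)$, and we view $\R^N$ as a subspace of $\R^N\times\Hs$. Let $(T,\nu)$ be a measure space with $\nu(T)\le e^q$, and let $\xi:T\to\R^N$ be measurable with
\begin{equation}\label{bessel}
\int\ip{y}{\xi}^2d\nu\le|y|^2\qquad\text{for all }y\in\R^N.
\end{equation}
By duality, $|\int h\,\xi\,d\nu|^2\le\int h^2d\nu$ for $h\in L^2(\nu)$. We denote the norm of $L^w(\nu\otimes\P)$ by $\norm{\cdot}_{w,\nu}$.

\begin{prop}\label{ibp}
Let $c=(c_\tau)_{\tau\in T}$ be a measurable family of real polynomials in $(G,Z)$ of degree at most $q^5$. Suppose that $\norm{c}_{v,\nu}\le B$ and $\norm{J\xi}_{v,\nu}\le B$ for some $B\ge1$. Then there is an $\Hs$-valued polynomial $W$ in $(G,Z)$ such that
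\[
\E\int c\,\nabla^3\psi(U)[J\xi,J\xi,J\xi]\,d\nu=\E\ip{W}{\nabla\psi(U)}\qquad\text{for all }\psi\in C_c^\infty(\Hs),
\]
and $\norm{\ip{\theta}{W}}_q\lesssim B^3$ for every unit vector $\theta\in\Hs$.
\end{prop}

\begin{proof}
\textit{Step 1: splitting the cubic term.} Put $a_j:=JQ_j\xi$, so that $a_{2q}=J\xi$. Every symmetric trilinear form $\Xi$ satisfies
\begin{align*}
\Xi[J\xi,J\xi,J\xi]=\Xi[a_0,a_0,a_0]+\sum_{j=1}^{2q}\Bigl(&\Xi[a_j,a_j,a_j-a_{j-1}]+\Xi[a_j,a_{j-1},a_j-a_{j-1}]\\
&+\Xi[a_{j-1},a_{j-1},a_j-a_{j-1}]\Bigr).
\end{align*}
Define vector fields with values in $\R^N\times\Hs$ by
\[
\zeta_0:=(0,\,s^{-1}c\,a_0),\qquad\zeta_j:=\bigl(c\,(Q_j-Q_{j-1})\xi,\,0\bigr),\quad j\ge1.
\]
Then $\partial_{\zeta_0}U=c\,a_0$ and $\partial_{\zeta_j}U=c\,(a_j-a_{j-1})$. By H\"older's inequality and Proposition \ref{cutoff} (iii), (iv),
\begin{equation}\label{zeta}
\norm{\zeta_j}_{u,\nu}\lesssim2^{-j}B^2,\qquad0\le j\le2q.
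\end{equation}
It thus suffices to treat $6q+1$ expressions of the form
\[
\E\int\nabla^3\psi(U)[a,a',\partial_\zeta U]\,d\nu,\qquad a=JQ\xi,\quad a'=JQ'\xi,\quad\zeta=\zeta_j,
\]
where $Q,Q'\in\{Q_0,\dotsc,Q_j\}$.

\textit{Step 2: two integrations by parts.} Applying $\E[\partial_\zeta\varphi]=\E[\varphi\,\delta(\zeta)]$ to $\varphi=\nabla^2\psi(U)[a,a']$ gives
\[
\E\,\nabla^3\psi(U)[a,a',\partial_\zeta U]=\E\,\nabla^2\psi(U)[a,b]+\E\,\nabla^2\psi(U)[a',b'],
\]
where $b:=\delta(\zeta)a'-\partial_\zeta a'$ and $b':=-\partial_\zeta a$. We deal with the first term. The second is handled in the same way, with $Q$ and $Q'$ interchanged. Since $a=\partial_{Q\xi}U$, in orthonormal coordinates of $\Hs$ we have
\[
\E\int\nabla^2\psi(U)[a,b]\,d\nu=\sum_i\E\Bigl\langle\nabla\bigl(\partial_i\psi(U)\bigr),\,Q\int b_i\,\xi\,d\nu\Bigr\rangle=\E\ip{W'}{\nabla\psi(U)}.
\]
Here the polynomial $W'$ is defined by
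\[
\ip{\theta}{W'}=\delta\Bigl(Q\int\ip{\theta}{b}\,\xi\,d\nu\Bigr),\qquad\theta\in\Hs.
\]

\textit{Step 3: the estimate.} Let $|\theta|=1$. All polynomials that occur have degree $\lesssim1$. Lemma \ref{bern}, Proposition \ref{cutoff} (i) and the dual form of \eqref{bessel} therefore give
\begin{equation}\label{west}
\norm{\ip{\theta}{W'}}_q\lesssim\Bnorm{\Bigl(\int\ip{\theta}{b}^2d\nu\Bigr)^{1/2}}_{2q}.
\end{equation}
The polynomial $y:=(JQ')^*\theta$ does not depend on $\tau\in T$, and $\ip{\theta}{a'}=\ip{y}{\xi}$. Hence $|\ip{\theta}{b}|\le\alpha\beta$, where
\[
\alpha:=\bigl(\ip{y}{\xi}^2+|\nabla\ip{y}{\xi}|^2\bigr)^{1/2},\qquad\beta:=\bigl(\delta(\zeta)^2+|\zeta|^2\bigr)^{1/2}.
\]
By \eqref{bessel}, $\int\alpha^2d\nu\le|y|^2+|\nabla y|^2$. We combine Lemma \ref{bern} in turn with Proposition \ref{cutoff} (ii), with Proposition \ref{cutoff} (iv) and with \eqref{zeta}, and obtain
\[
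\Bnorm{\Bigl(\int\alpha^2d\nu\Bigr)^{1/2}}_{2q}\lesssim2^j,\qquad\norm{\alpha}_{u,\nu}\lesssim B,\qquad\norm{\beta}_{u,\nu}\lesssim2^{-j}B^2.
\]
Let $\mathcal N:=\{\beta>2\norm{\beta}_{u,\nu}\}$. The contribution of the complement of $\mathcal N$ to \eqref{west} is $\lesssim2^j\cdot2^{-j}B^2$. By Markov's inequality $(\nu\otimes\P)(\mathcal N)\le2^{-u}$. Since $\nu(T)\le e^q$, H\"older's inequality bounds the contribution of $\mathcal N$ by
\[
e^{q/2}\norm{\alpha\beta\1_{\mathcal N}}_{2q,\nu}\le e^{q/2}\,2^{2-q^2/2}\norm{\alpha}_{u,\nu}\norm{\beta}_{u,\nu}\lesssim B^3.
\]
Summing the $2(6q+1)$ polynomials $W'$ gives $W$.
\end{proof}

\section{Gaussian coupling on product spaces}\label{coupling}
\subsection{Preparations}\label{preps}
We first explain how a velocity field yields a coupling when a little mass is allowed to appear and disappear.

\begin{lemma}\label{transport}
Let $(\lambda_t)_{0\le t\le1}$ be a weakly continuous family of probability measures on a finite-dimensional space $\Hs$. Let $V_t(x)$ be a Borel vector field with $\sup_t\norm{V_t}_{L^q(\lambda_t)}<\infty$, and let $(\sigma_t)$ be a measurable family of finite signed measures. Suppose that, for all $\psi\in C_c^\infty(\Hs)$, the function $t\mapsto\int\psi\,d\lambda_t$ is absolutely continuous with
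\[
\frac d{dt}\int\psi\,d\lambda_t=\int\ip{V_t}{\nabla\psi}\,d\lambda_t+\int\psi\,d\sigma_t.
\]
Suppose also that $\int_0^1|\sigma_t|(\Hs)\,dt\le\eps$, and that $\int_0^1\norm{\ip{\theta}{V_t}}_{L^q(\lambda_t)}dt\le B$ for all unit vectors $\theta$. Then there are random vectors $U_0\sim\lambda_0$ and $U_1\sim\lambda_1$ and an event $\Omega_0$ of probability at least $1-\eps$ such that $\norm{\ip{\theta}{U_1-U_0}\1_{\Omega_0}}_q\le B$ for all unit vectors $\theta$.
\end{lemma}

\begin{proof}
Letting $\psi$ tend to $1$ shows that $\sigma_t(\Hs)=0$ for almost every $t$. Hence the measures
\[
\lambda_t':=\lambda_t+\int_0^t\sigma_\tau^-\,d\tau+\int_t^1\sigma_\tau^+\,d\tau
\]
have a common total mass, which is at most $1+\eps$. Let $h_t:=d\lambda_t/d\lambda_t'\in[0,1]$. Then $(\lambda_t')$ is a weakly continuous solution of the continuity equation $\partial_t\lambda_t'+\operatorname{div}(h_tV_t\lambda_t')=0$, and its velocity $h_tV_t$ lies in $L^q(\lambda_t'\,dt)$.

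For such a solution, the superposition principle \cite[Theorem 8.2.1]{AGS08} provides a finite measure $\eta$ on absolutely continuous paths $(x_t)$ that has the marginals $\lambda_t'$ and is concentrated on solutions of $\dot x_t=(h_tV_t)(x_t)$. Since $h_t^q\le h_t$, Minkowski's inequality gives $\norm{\ip{\theta}{x_1-x_0}}_{L^q(\eta)}\le B$.

Let $\pi$ be the image of $h_0(x_0)h_1(x_1)\,\eta$ under $(x_0,x_1)$. Its marginals are dominated by $\lambda_0$ and $\lambda_1$. Its mass is at least $\int(h_0(x_0)+h_1(x_1)-1)\,d\eta\ge1-\eps$. We complete $\pi$ to a coupling by adding the normalized product of the two missing marginals, and let $\Omega_0$ be the event that the pair is drawn from $\pi$.
\end{proof}

Next we show that the sum of all Lindeberg replacements acts like a small velocity field. Let $X_1,\dotsc,X_n$ be independent, finitely supported, centered random vectors with identity covariance matrices, of arbitrary dimensions. Let $G=(G_1,\dotsc,G_n)\in\R^N$ be standard Gaussian, with blocks of the same dimensions and independent of $X=(X_1,\dotsc,X_n)$. A polynomial $f:\R^N\to\Hs$ is \textit{multi-affine} if, for each $k$,
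\[
f(y)=f_k(y)+J_k(y)y_k,
\]
where $f_k$ and $J_k$ do not depend on the block $y_k$. Then $J=(J_1,\dotsc,J_n)$ and $D_kf(X)=J_k(X)X_k$.

The second moment of a multi-affine polynomial depends only on the means and covariances of the blocks. Suppose that $Y$ arises from $X$ by replacing some blocks with those of $G$. Conditioning on the remaining blocks and using \eqref{hyper} and Jensen's inequality, we get
\begin{equation}\label{hybrid}
\norm{R(Y)}_w\le w^{p/2}\norm{R(X)}_w,\qquad w\ge2,
\end{equation}
for every multi-affine $R$ of degree at most $p$. We now fix
\[
r:=q^7,\qquad s:=r^{p+1}.
\]

\begin{prop}\label{lind}
Let $n\le e^q$, and let $f$ be multi-affine of degree at most $p$ with $\rho_r(f(X))\le2$. Let $U:=f(G)+sZ$, where $Z$ is standard Gaussian in $\Hs$ and independent of $(X,G)$. Let $U^{(k)}$ be obtained from $U$ by replacing $G_k$ with $X_k$. Then there is a polynomial $W$ in $(G,Z)$ with $\norm{\ip{\theta}{W}}_q\lesssim1$ for all unit vectors $\theta$ and
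\[
\Bigl|\sum_{k=1}^n\E\bigl[\psi(U)-\psi(U^{(k)})\bigr]-\E\ip{W}{\nabla\psi(U)}\Bigr|\le2^{-u}\norm{\psi}_\infty,\qquad\psi\in C_c^\infty(\Hs).
\]
\end{prop}

\begin{proof}
Since $\norm{J}_2^2=\sum_k\norm{D_kf(X)}_2^2\le4n$, condition \eqref{crude} holds. Let $T$ be the set of triples $(k,\xi,\vartheta)$, where $\xi\in\R^N$ is supported on block $k$ and $\vartheta\in[0,1]$. Define measures $\nu^G$ and $\nu^X$ on $T$ as follows. The index $k$ carries counting measure, $\xi$ has the law of $G_k$ or of $X_k$, respectively, and $\vartheta$ has density $3(1-\vartheta)^2$. Both measures have mass $n$ and satisfy \eqref{bessel}.

Expand $\psi(U)$ and $\psi(U^{(k)})$ around $f_k(G)+sZ$. The expectations of the terms of order at most two agree. With $\Delta:=\vartheta J\xi-J_kG_k$, Taylor's formula thus gives
\begin{equation}\label{taylor}
\sum_k\E\bigl[\psi(U)-\psi(U^{(k)})\bigr]=\frac16\,\E\int\nabla^3\psi(U+\Delta)[J\xi,J\xi,J\xi]\,d(\nu^G-\nu^X).
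\end{equation}
Let $\nu$ be either measure. We apply \eqref{hybrid} to $R(y)=J_k(y)y_k$ and use $n^{1/w}\le e$. This yields
\begin{equation}\label{mom}
\norm{J\xi}_{w,\nu}\le6r^{p/2},\qquad\norm{\Delta}_{w,\nu}\le12r^{p/2},\qquad q\le w\le r.
\end{equation}

It remains to remove the shift $\Delta$. Let $\Psi(x):=\E\psi(x+sZ)$, and let $H_i(Z)$ be the $i$-th Hermite tensor. Then $\nabla^i\Psi(x)=s^{-i}\E[\psi(x+sZ)H_i(Z)]$, and so $|\nabla^i\Psi|\le\sqrt{i!}\,s^{-i}\norm{\psi}_\infty$. In \eqref{taylor} we integrate out $Z$ and expand $\nabla^3\Psi(f(G)+\Delta)$ around $f(G)$ up to order $u-1$. By \eqref{mom}, the remainder contributes at most
\[
\frac{\sqrt{(u+3)!}}{u!}\,\frac{\norm{\psi}_\infty}{s^{u+3}}\,\E\int|J\xi|^3|\Delta|^u\,d\nu\le\Bigl(\frac{12r^{p/2}}s\Bigr)^{u+3}\norm{\psi}_\infty\le2^{-u}\norm{\psi}_\infty.
\]
After integration by parts in $Z$, the Taylor polynomial contributes
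\[
\E\int c\,\nabla^3\psi(U)[J\xi,J\xi,J\xi]\,d\nu,\qquad c:=\sum_{i<u}c_i,\quad c_i:=\frac{\ip{H_i(Z)}{\Delta^{\otimes i}}}{i!\,s^i}.
\]
Here $c$ is a polynomial in $(G,Z)$ of degree at most $(p+1)u\le q^5$. Given $G$, the variable $c_i$ has degree $i$ in $Z$ and $L^2$-norm at most $|\Delta/s|^i$. For $1\le i<u$ we have $iv\le r$, so \eqref{hyper} and \eqref{mom} give
\[
\norm{c_i}_{v,\nu}\le\bigl(\sqrt v\,\norm{\Delta}_{iv,\nu}/s\bigr)^i\le1.
\]
Thus $\norm{c}_{v,\nu}\le u+e$. Proposition \ref{ibp} therefore applies to both measures with $B\lesssim1$, and we let $W$ be one sixth of the difference of the two resulting polynomials.
\end{proof}

\subsection{The abstract coupling bound}

\begin{theorem}[Dimension-free coupling]\label{main}
For every $p\ge1$ there is an $A=A(p)$ with the following property. Let $X_1,\dotsc,X_n$ be independent random variables with values in arbitrary measurable spaces. Let $F$ be a square-integrable functional of them, of degree at most $p$, with values in a separable Hilbert space $\Hs$. Then for every real $q\ge\max(2,\log n)$ there is a coupling of $F$ and $F^\gamma$ such that
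\[
\bigl\lVert\ip{\theta}{F-F^\gamma}\bigr\rVert_q\le q^A\rho_{q^A}(F)\,|\theta|\qquad\text{for all }\theta\in\Hs.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}[(a)]
\item If $\dim\Hs<\infty$, summing over an orthonormal basis bounds the $2$-Wasserstein distance by $\sqrt{\dim\Hs}\;q^A\rho_{q^A}(F)$. For sums of bounded i.i.d.\ vectors this is Zhai's theorem \cite{Zha18}, up to the power of the logarithm. See \cite{EMZ20,Bon20,FSWW26,CMU26} for refinements and related couplings. A bound on the Euclidean norm leaves open that the whole error points in one fixed direction. Theorem \ref{main} excludes this, which is what the applications need.
\item Up to the factor $q^A$, the bound is optimal already for a sum of Rademacher variables, because such a sum is integer-valued.
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
\textit{Step 1: reductions.} Replacing $q$ by the least integer above $\max(q,q_0)$ only changes $A$. We may thus use the conventions of Subsections \ref{cutoffs} and \ref{preps}. If $\rho_r(F)$ is zero or infinite there is nothing to prove. So let $\E F=0$ and $\rho_r(F)=1$. We must find a coupling with $\norm{\ip{\theta}{F-F^\gamma}}_q\lesssim1$ for all unit vectors $\theta$.

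Choose increasing finite partitions of the $n$ coordinate spaces such that the corresponding conditional expectations $F^{[i]}$ of $F$ converge to $F$ in $L^2$. This conditioning commutes with each $D_k$. Hence $F^{[i]}$ has degree at most $p$ and $\rho_r(F^{[i]})\le1$. By isometry, $(F^{[i]})^\gamma\to F^\gamma$ in $L^2$. Any sequence of couplings of $F^{[i]}$ and $(F^{[i]})^\gamma$ is therefore tight, and the desired bound passes to a weak limit by Fatou's lemma.

We may thus assume that each $X_k$ takes finitely many values and that $\dim\Hs<\infty$. Identify $X_k$ with the vector $(e_{k,a}(X_k))_a$. Then $F=\Phi(X)$ and $F^\gamma=\Phi(G)$ for a multi-affine polynomial $\Phi$ of degree at most $p$.

\textit{Step 2: interpolation.} Let $I\subseteq\{1,\dotsc,n\}$ contain each index independently with probability $t$, and let $I,X,G,Z$ be independent. Put $Y_k:=G_k$ for $k\in I$ and $Y_k:=X_k$ otherwise. Let $\lambda_t$ be the law of $U:=\Phi(Y)+sZ$. It depends polynomially on $t$, and
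\begin{align}
\frac d{dt}\int\psi\,d\lambda_t&=\sum_{k=1}^n\Bigl(\E[\psi(U)\,|\,k\in I]-\E[\psi(U)\,|\,k\notin I]\Bigr)\notag\\
&=\frac1t\,\E\sum_{k\in I}\bigl[\psi(U)-\psi(U^{(k)})\bigr],\label{deriv}
\end{align}
where $U^{(k)}$ has $X_k$ in place of $G_k$.

Condition on $I$ and $X_{I^c}=(X_j)_{j\notin I}$, which take finitely many values. Then $\Phi(Y)$ is a multi-affine polynomial in $(G_k)_{k\in I}$. Call $(I,X_{I^c})$ \textit{good} if $\E[|D_kF|^r\,|\,I,X_{I^c}]\le2^r$ for all $k\in I$. By Markov's inequality this fails with probability at most $n2^{-r}$. For a good value let $W$ be given by Proposition \ref{lind}, and otherwise let $W:=0$.

For $t\ge2^{-u}$ put $V_t(x):=t^{-1}\E[W\,|\,U=x]$. Then $\norm{\ip{\theta}{V_t}}_{L^q(\lambda_t)}\lesssim1/t$ for unit vectors $\theta$. The expression \eqref{deriv} differs from $\int\ip{V_t}{\nabla\psi}\,d\lambda_t$ by at most
\[
t^{-1}\bigl(2^{-u}+2n^22^{-r}\bigr)\norm{\psi}_\infty\le2^{1-u}t^{-1}\norm{\psi}_\infty.
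\]
By the Riesz representation theorem, the difference is $\int\psi\,d\sigma_t$ for a signed measure with $|\sigma_t|(\Hs)\le2^{1-u}/t$. For $t<2^{-u}$ put $V_t:=0$ and $\sigma_t:=\partial_t\lambda_t$, so that $|\sigma_t|(\Hs)\le2n$. Measurability in $t$ is clear, because $t$ enters only through the factor $1/t$ and the weights of a finite mixture. We obtain
\[
\int_0^1\norm{\ip{\theta}{V_t}}_{L^q(\lambda_t)}dt\lesssim u\lesssim1,\qquad\int_0^1|\sigma_t|(\Hs)\,dt\le2^{1-u}(n+u)\le2^{-u/2}.
\]

\textit{Step 3: the coupling.} Lemma \ref{transport} gives $U_0\sim\lambda_0$, $U_1\sim\lambda_1$ and an event $\Omega_0$ with $\P(\Omega_0^c)\le2^{-u/2}$ and $\norm{\ip{\theta}{U_1-U_0}\1_{\Omega_0}}_q\lesssim1$. By sampling from conditional laws we may write
\[
U_0=F+sZ_0,\qquad U_1=F^\gamma+sZ_1,
\]
where $Z_0$ and $Z_1$ are standard Gaussian. Note that $\norm{\ip{\theta}{sZ_i}}_{2q}\le s\sqrt{2q}\lesssim1$.

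Since $F=\sum_k\E[D_kF|\F_k]$, we have $\norm{F}_{2q}\le n$, and \eqref{hyper} gives $\norm{F^\gamma}_{2q}\lesssim n$. By the Cauchy--Schwarz inequality,
\[
\norm{\ip{\theta}{U_1-U_0}\1_{\Omega_0^c}}_q\lesssim n\,2^{-u/(4q)}\le e^q2^{-q^2/4}\le1.
\]
The triangle inequality now yields $\norm{\ip{\theta}{F-F^\gamma}}_q\lesssim1$.
\end{proof}

\section{Proofs of applications}\label{proofs}
In this section $q\ge\max(2,\log n)$ is real, and the exponent $A$ may increase from line to line. We repeatedly use
\begin{equation}\label{max}
\Bnorm{\max_{i\le m}|Y_i|}_q\le m^{1/q}\max_{i\le m}\norm{Y_i}_q.
\end{equation}
Thus a maximum over polynomially many terms in $n$ costs only a constant factor.

\subsection{Proofs of Theorem \ref{kmt} and Corollary \ref{ustat}}
\begin{proof}[Proof of Theorem \ref{kmt}]
Let $L:=\lceil\log_2n\rceil\le2q$ and put $F_k:=F$ for $k>n$. Let $\mathbf F$ be the vector of all increments $F_b-F_a$, where $(a,b]$ runs through the dyadic subintervals of $(0,2^L]$ of lengths $1,2,\dotsc,2^L$. It has degree at most $p$, and
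\[
D_k(F_b-F_a)=\E[D_kF|\F_b]-\E[D_kF|\F_a].
\]
For each fixed length, these are the differences of a martingale with terminal value $D_kF$. Burkholder's square function inequality therefore gives $\rho_w(\mathbf F)\le w\sqrt{L+1}\,\rho_w(F)$ for $w\ge2$.

Every interval $(0,k]$ is a disjoint union of at most $L+1$ dyadic intervals. Hence $F_k-F_k^\gamma=\ip{\theta_k}{\mathbf F-\mathbf F^\gamma}$ with $|\theta_k|\le\sqrt{L+1}$. The claim follows from Theorem \ref{main} and \eqref{max}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ustat}]
Take $F:=U_n$, so that $F_k=U_k$. By the inequalities of Burkholder and Minkowski, martingale differences satisfy $\norm{\sum_id_i}_w\le w(\sum_i\norm{d_i}_w^2)^{1/2}$ for $w\ge2$. Given $X_i$, the $i$-th martingale difference of a degenerate $U$-statistic is a degenerate $U$-statistic of one order less. By induction, such a statistic of order $j$ in at most $n$ variables, with kernel bounded by $1$, has $L^w$-norm at most $(w\sqrt n)^j$. Applying this to $D_kF$, given $X_k$, shows that $\rho_w(F)\le(w\sqrt n)^{p-1}$. Theorem \ref{kmt} now gives
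\[
\Bnorm{\max_{k\le n}|U_k-U_k^\gamma|}_q\le q^An^{(p-1)/2}.
\]
Realize $G_{k,a}$ as the white noise integral of $\1_{(k-1,k]}\otimes e_{k,a}$. Then $p!\,(\mathcal I_k-U_k^\gamma)=I_p(\1_{B_k}\otimes h)$, where $B_k$ consists of the points of $(0,k]^p$ that have two coordinates in the same interval $(i-1,i]$. The volume of $B_k$ is at most $p^2n^{p-1}$. By \eqref{hyper} and \eqref{max}, the maximum of $|\mathcal I_k-U_k^\gamma|$ over $k\le n$ also has $L^q$-norm at most $q^An^{(p-1)/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{emp}}
Let $H_1,\dotsc,H_d$ be the marginal distribution functions. The randomized probability integral transform yields i.i.d.\ vectors $X_k'$ with uniform marginals such that, almost surely and for all $x$, we have $X_k\le x$ if and only if $X_k'\le(H_1(x_1),\dotsc,H_d(x_d))$. We may therefore assume that the marginals are uniform on $(0,1]$.

Let $L:=\lceil\log_2n\rceil$. A \textit{dyadic box} is a product of $d+1$ half-open dyadic subintervals of $(0,1]$, each of length at least $2^{-L}$. Let $\mathbf u(z)$ be the vector of the indicators of all dyadic boxes at the point $z\in(0,1]^{d+1}$. Every point lies in exactly $(L+1)^{d+1}$ of them. So the functional
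\[
F:=\sum_{k=1}^n\Bigl(\mathbf u(k2^{-L},X_k)-\E\,\mathbf u(k2^{-L},X_k)\Bigr)
\]
has degree one, and $|D_kF|\le2(L+1)^{(d+1)/2}$.

If $x\in[0,1]^d$ lies in the grid $2^{-L}\mathbb Z^d$, then $(0,k2^{-L}]\times(0,x]$ is a disjoint union of at most $(L+1)^{d+1}$ dyadic boxes. Hence $S(k,x)=\ip{\theta_{k,x}}{F}$ with $|\theta_{k,x}|\le(L+1)^{(d+1)/2}$. Take the coupling of Theorem \ref{main} and put $K(k,x):=\ip{\theta_{k,x}}{F^\gamma}$. These variables have the joint law of the Kiefer process on the grid. There are at most $(2n)^{d+1}$ pairs $(k,x)$, so \eqref{max} gives
\begin{equation}\label{grid}
\Bnorm{\max_{k\le n}\,\max_{x\text{ in the grid}}|S(k,x)-K(k,x)|}_q\le C_d\,q^A(L+1)^{d+1}.
\end{equation}

The increment $K(k,x)-K(k,y)$ of a Kiefer process has variance at most $2^L\sum_i|x_i-y_i|$. The process thus has a version that is continuous in $x$, and we extend $K$ to such a version by sampling from its conditional law. Rescale a grid cell to the unit cube. Dudley's entropy bound and Gaussian concentration then show that the oscillation of $K(k,\cdot)$ on the cell has $L^q$-norm at most $C_d\sqrt q$. By \eqref{max}, the same holds for the maximum over all $k$ and all cells.

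Rounding $x$ down to the grid changes the orthant only within $d$ slabs of the form $\{y:j2^{-L}<y_i\le(j+1)2^{-L}\}$, each of probability at most $1/n$. So $S(k,x)$ changes by at most $d(1+N_*)$, where $N_*$ is the largest number of sample points in such a slab. A binomial variable with mean at most $1$ has $L^q$-norm at most $Cq$. Hence $\norm{N_*}_q\le C_dq$ by \eqref{max}. Together with \eqref{grid} and $L+1\le C\log n\le Cq$, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{vc}}
Here $C$ depends only on $C_0$ and $\beta$. We may assume that the $\sigma$-field of $E$ is generated by $\Cl$, and we put $\mathbb B(g):=\alpha_n(g)^\gamma$ for $g\in L^2(\mu)$.

\textit{Step 1: a finite class.} Let $\Cl_0\subseteq\Cl$ be an $n^{-1/2}$-net in $L^2(\mu)$ with at most $(C_0\sqrt n)^\beta$ elements. Consider the differences $h=g-g'$ of elements of $\Cl$ with $\norm{h}_{L^2(\mu)}\le n^{-1/2}$. For these, the maximal inequality for VC type classes \cite[Proposition 2.1]{GG01} states that $\E\sup_h|\alpha_n(h)|\le Cn^{-1/2}\log n$. Talagrand's inequality \cite{Tal96} then gives $\norm{\sup_h|\alpha_n(h)|}_q\le Cqn^{-1/2}$. The same bound holds for $\mathbb B$, by Dudley's entropy bound and Gaussian concentration. As $\beta\ge2$, it suffices to treat $\Cl_0$.

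\textit{Step 2: a factorization.} Let $L$ be the least integer with $2^{\beta L}\ge n$, so that $L\le2q$. Given a probability measure $\lambda$, choose $2^{-j}$-nets $\mathcal N_j\subseteq\Cl$ in $L^2(\lambda)$ with $|\mathcal N_j|\le C2^{\beta j}$, for $0\le j\le L$. Let $\mathbf u^\lambda$ be the vector of functions that lists the elements of $\mathcal N_0$ and, for each $j\geq1$ and $g\in\mathcal N_j$, the difference between $g$ and a nearest element of $\mathcal N_{j-1}$. Then
\[
\int|\mathbf u^\lambda|^2d\lambda\le C\sum_{j=0}^L2^{(\beta-2)j}\le Cq\,n^{1-2/\beta}=:R^2.
\]
By telescoping, each $g\in\Cl$ is within $2^{-L}$ in $L^2(\lambda)$ of an element of $\mathcal N_L$ of the form $\ip{\theta_g^\lambda}{\mathbf u^\lambda}$, where $|\theta_g^\lambda|^2=L+1$.

To turn the bound on $\mathbf u^\lambda$ into a pointwise one, we iterate as in the partial coloring method of \cite{Mat95}. Put
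\[
E_0:=E,\qquad\lambda_i:=\mu(\,\cdot\,|E_i),\qquad E_{i+1}:=E_i\cap\{|\mathbf u^{\lambda_i}|>2R\},
\]
and stop early if a null set is reached. Then $\mu(E_i)\le4^{-i}$. Define
\[
\mathbf u:=\bigl(\mathbf u^{\lambda_i}\1_{E_i\setminus E_{i+1}}\bigr)_{i<L},\qquad\theta_g:=(\theta_g^{\lambda_i})_{i<L},\qquad\bar g:=\ip{\theta_g}{\mathbf u}.
\]
We have $|\mathbf u|\le2R$, $|\theta_g|\le L+1$, $|\bar g|\le1$ and
\[
\int(g-\bar g)^2d\mu\le4^{-L}\sum_{i<L}\mu(E_i)+\mu(E_L)\le3n^{-2/\beta}.
\]

\textit{Step 3: the coupling.} Apply Theorem \ref{main} to $F:=n^{-1/2}\sum_k(\mathbf u(X_k)-\int\mathbf u\,d\mu)$, for which $|D_kF|\le4R/\sqrt n$. This gives
\[
\norm{\alpha_n(\bar g)-\mathbb B(\bar g)}_q\le4q^A(L+1)R/\sqrt n\le Cq^{A+2}n^{-1/\beta}.
\]
By Bernstein's inequality and the Gaussian moment bound, $\alpha_n(g-\bar g)$ and $\mathbb B(g-\bar g)$ have $L^q$-norm at most $Cq\,n^{-1/\beta}$. Applying \eqref{max} to $g\in\Cl_0$ completes the proof. \qed

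\begin{thebibliography}{LLSSX26}

\bibitem[AGS08]{AGS08}
L.~Ambrosio, N.~Gigli, and G.~Savar\'e.
\newblock {\em Gradient flows in metric spaces and in the space of probability measures}.
\newblock Birkh\"auser, Basel, second edition, 2008.

\bibitem[Ban98]{Ban98}
W.~Banaszczyk.
\newblock Balancing vectors and Gaussian measures of $n$-dimensional convex bodies.
\newblock {\em Random Structures Algorithms}, 12:351--360, 1998.

\bibitem[BE95]{BE95}
P.~Borwein and T.~Erd\'elyi.
\newblock {\em Polynomials and polynomial inequalities}.
\newblock Springer, New York, 1995.

\bibitem[Bec85]{Bec85}
J.~Beck.
\newblock Lower bounds on the approximation of the multivariate empirical process.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 70:289--306, 1985.

\bibitem[BM06]{BM06}
P.~Berthet and D.~M. Mason.
\newblock Revisiting two strong approximation results of Dudley and Philipp.
\newblock In {\em High dimensional probability}, IMS Lecture Notes Monogr. Ser. 51, pages 155--172, 2006.

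\bibitem[Bon20]{Bon20}
T.~Bonis.
\newblock Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem.
\newblock {\em Probab. Theory Related Fields}, 178:827--860, 2020.

\bibitem[Bor82]{Bor82}
I.~S. Borisov.
\newblock Approximation of empirical fields, constructed with respect to vector observations with dependent components.
\newblock {\em Siberian Math. J.}, 23, 1982.

\bibitem[CCLZ26]{CCLZ26}
F.~Chen, S.~Chewi, J.~Lu, and M.~S. Zhang.
\newblock Sharp Gaussian divergence and Bernstein--Markov inequalities.
\newblock arXiv:2609.32851, 2026.

\bibitem[CH88]{CH88}
M.~Cs\"org\H{o} and L.~Horv\'ath.
\newblock A note on strong approximations of multivariate empirical processes.
\newblock {\em Stochastic Process. Appl.}, 28:101--109, 1988.

\bibitem[CMU26]{CMU26}
M.~D. Cattaneo, R.~P. Masini, and W.~G. Underwood.
\newblock Higher-order Yurinskii coupling.
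\newblock arXiv:2611.41795, 2026.

\bibitem[CY25]{CY25}
M.~D. Cattaneo and R.~Yu.
\newblock Strong approximations for empirical processes indexed by Lipschitz functions.
\newblock {\em Ann. Statist.}, 53, 2025.

\bibitem[DDP84]{DDP84}
H.~Dehling, M.~Denker, and W.~Philipp.
\newblock Invariance principles for von Mises and $U$-statistics.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 67:139--167, 1984.

\bibitem[DKP22]{DKP22}
C.~D\"obler, M.~Kasprzak, and G.~Peccati.
\newblock The multivariate functional de Jong CLT.
\newblock {\em Probab. Theory Related Fields}, 184:367--399, 2022.

\bibitem[D\"ob24]{Doe24}
C.~D\"obler.
\newblock New bounds for normal approximation on product spaces with applications to monochromatic edges, random sums and an infinite de Jong CLT.
\newblock arXiv:2403.14334, 2024.

\bibitem[EI20]{EI20}
A.~Eskenazis and P.~Ivanisvili.
\newblock Dimension independent Bernstein--Markov inequalities in Gauss space.
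\newblock {\em J. Approx. Theory}, 253:105377, 2020.

\bibitem[EMZ20]{EMZ20}
R.~Eldan, D.~Mikulincer, and A.~Zhai.
\newblock The CLT in high dimensions: quantitative bounds via martingale embedding.
\newblock {\em Ann. Probab.}, 48:2494--2524, 2020.

\bibitem[FSWW26]{FSWW26}
X.~Fang, Z.-Y. Su, J.~Wang, and X.~Wang.
\newblock Sharp fourth-moment Wasserstein CLT bounds.
\newblock arXiv:2610.35354, 2026.

\bibitem[GG01]{GG01}
E.~Gin\'e and A.~Guillou.
\newblock On consistency of kernel density estimators for randomly censored data: rates holding uniformly over adaptive intervals.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 37:503--522, 2001.

\bibitem[HAO24]{HAO24}
K.~H. Huang, M.~Austern, and P.~Orbanz.
\newblock Gaussian universality for approximately polynomial functions of high-dimensional data.
\newblock arXiv:2403.10711, 2024.

\bibitem[Hau95]{Hau95}
D.~Haussler.
\newblock Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension.
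\newblock {\em J. Combin. Theory Ser. A}, 69:217--232, 1995.

\bibitem[Jan97]{Jan97}
S.~Janson.
\newblock {\em Gaussian Hilbert spaces}.
\newblock Cambridge University Press, 1997.

\bibitem[Kan12]{Kan17}
D.~M. Kane.
\newblock A structure theorem for poorly anticoncentrated Gaussian chaoses and applications to the study of polynomial threshold functions.
\newblock arXiv:1204.0543, 2012.

\bibitem[KMT75]{KMT75}
J.~Koml\'os, P.~Major, and G.~Tusn\'ady.
\newblock An approximation of partial sums of independent RV's, and the sample DF. I.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 32:111--131, 1975.

\bibitem[Kol94]{Kol94}
V.~I. Koltchinskii.
\newblock Koml\'os--Major--Tusn\'ady approximation for the general empirical process and Haar expansions of classes of functions.
\newblock {\em J. Theoret. Probab.}, 7:73--118, 1994.

\bibitem[LLSSX26]{LLSSX26}
C.~Liu, S.-H. Liu, Q.-M. Shao, H.~Shi, and J.-Y. Xu.
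\newblock Berry--Esseen bounds for degenerate $U$-statistics.
\newblock arXiv:2612.30656, 2026.

\bibitem[Mas89]{Mas89}
P.~Massart.
\newblock Strong approximation for multivariate empirical and related processes, via KMT constructions.
\newblock {\em Ann. Probab.}, 17:266--291, 1989.

\bibitem[Mat95]{Mat95}
J.~Matou\v{s}ek.
\newblock Tight upper bounds for the discrepancy of half-spaces.
\newblock {\em Discrete Comput. Geom.}, 13:593--601, 1995.

\bibitem[MNT20]{MNT20}
J.~Matou\v{s}ek, A.~Nikolov, and K.~Talwar.
\newblock Factorization norms and hereditary discrepancy.
\newblock {\em Int. Math. Res. Not.}, 2020(3):751--780, 2020.

\bibitem[MOO10]{MOO10}
E.~Mossel, R.~O'Donnell, and K.~Oleszkiewicz.
\newblock Noise stability of functions with low influences: invariance and optimality.
\newblock {\em Ann. of Math. (2)}, 171:295--341, 2010.

\bibitem[NPR10]{NPR10}
I.~Nourdin, G.~Peccati, and G.~Reinert.
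\newblock Invariance principles for homogeneous sums: universality of Gaussian Wiener chaos.
\newblock {\em Ann. Probab.}, 38:1947--1985, 2010.

\bibitem[OV00]{OV00}
F.~Otto and C.~Villani.
\newblock Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality.
\newblock {\em J. Funct. Anal.}, 173:361--400, 2000.

\bibitem[Rio94]{Rio94}
E.~Rio.
\newblock Local invariance principles and their application to density estimation.
\newblock {\em Probab. Theory Related Fields}, 98:21--45, 1994.

\bibitem[Rot79]{Rot79}
V.~I. Rotar'.
\newblock Limit theorems for polylinear forms.
\newblock {\em J. Multivariate Anal.}, 9:511--530, 1979.

\bibitem[Tal96]{Tal96}
M.~Talagrand.
\newblock New concentration inequalities in product spaces.
\newblock {\em Invent. Math.}, 126:505--563, 1996.

\bibitem[Tus77]{Tus77}
G.~Tusn\'ady.
\newblock A remark on the approximation of the sample DF in the multidimensional case.
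\newblock {\em Period. Math. Hungar.}, 8:53--55, 1977.

\bibitem[Zha18]{Zha18}
A.~Zhai.
\newblock A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate.
\newblock {\em Probab. Theory Related Fields}, 170:821--845, 2018.

\end{thebibliography}
\end{document}
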